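\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,titlesec,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\titleformat{\section}[runin]{\normalfont\bfseries}{\thesection}{1em}{}
\newcommand{\Ql}{\overline{\mathbf{Q}}_\ell}
\newcommand{\F}{\mathbf{F}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\Gm}{\mathbf{G}_m}
\newcommand{\Ga}{\mathbf{G}_a}
\newcommand{\HH}{\operatorname{H}}
\newcommand{\RG}{R\Gamma}
\newcommand{\pD}{{}^pD}
\newcommand{\pH}{{}^p\mathcal{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\sing}{\mathfrak{S}}
\newcommand{\hK}{\widehat{K}}

\title{Exterior powers of the sheaf of roots and error terms in Goldbach problems over $\F_q[t]$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
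\maketitle
\begin{abstract}
We bound the stalks of the Fourier transforms of exterior powers of the sheaf of roots of a polynomial. As a consequence, over a fixed large finite field of any characteristic, the prime pair, binary Goldbach and two-point Chowla problems have square-root error terms in mean square, and the three primes theorem holds with error term $X^{3/2+\varepsilon}$.
\end{abstract}

\section{Basic notations.}
Let $q$ be a power of a prime $p$, possibly $p=2$, and let $\psi$ be a nontrivial additive character of $\F_q$. Choose a prime $\ell\ne p$ and identify $\Ql$ with $\mathbf{C}$. Varieties and constructible $\Ql$-complexes are defined over finite extensions of $\F_q$. Their cohomology is taken over $\overline{\F}_q$, and Tate twists are omitted where they play no role. A complex lies in $\pD^{\le c}$ if, for all $j$, its $j$th cohomology sheaf has support of dimension at most $c-j$. We refer to \cite{BBD} for perverse sheaves.

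Write $M_n$ for the set of monic polynomials of degree $n$ in $\F_q[t]$, and $|f|=q^{\deg f}$. The M\"obius, von Mangoldt and Euler functions are $\mu$, $\Lambda$, $\varphi$. Divisors of polynomials are monic, and $P$ is a monic irreducible polynomial. The letter $C$ denotes an absolute constant, which may change from line to line. Throughout, $n\ge4$ and $N=n+1$.

\section{Introduction.}
Let $s\in\{2,3\}$ and $u=(u_1,\dots,u_s)\in(\F_q^\times)^s$. Let $I_u$ be the set of polynomials $h$ with $\deg\big(h-(u_1+\dots+u_s)t^n\big)<n$. For $h\in I_u$ put
\[
R_u(h)=\sum_{\substack{f_1,\dots,f_s\in M_n\\ u_1f_1+\dots+u_sf_s=h}}\Lambda(f_1)\cdots\Lambda(f_s).
\]
The choice $u=(1,-1)$ counts prime pairs, while $(1,1)$ and $(1,1,1)$ give the binary and ternary Goldbach problems. The Hardy--Littlewood prediction for $R_u(h)$ is $\sing_s(h)q^{(s-1)n}$, where
\[
\sing_s(h)=\prod_{P\nmid h}\Big(1-\frac{(-1)^s}{(|P|-1)^s}\Big)\prod_{P\mid h}\Big(1+\frac{(-1)^s}{(|P|-1)^{s-1}}\Big).
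\]
This note is about the size of the error in that prediction.

\begin{theorem}\label{main}
There is an absolute constant $C$ such that the following hold for all $q$, $n$ and $u$.
\begin{enumerate}
\item[(a)] If $s=2$, then
$\displaystyle\sum_{0\ne h\in I_u}\big|R_u(h)-\sing_2(h)q^n\big|^2\le C^nq^{2n+4}$.
\item[(b)] If $s=3$, then
$\big|R_u(h)-\sing_3(h)q^{2n}\big|\le C^nq^{3n/2+3}$ for every $h\in I_u$.
\item[(c)] $\displaystyle\sum_{\deg h<n}\Big|\sum_{f\in M_n}\mu(f)\mu(f+h)\Big|^2\le C^nq^{2n+4}$.
\end{enumerate}
\end{theorem}

Put $X=q^n$, and fix any $q$ exceeding a constant that depends only on $\varepsilon>0$. Then (a) and (c) are $O_q(X^{2+\varepsilon})$, which is square-root cancellation in mean square, and (b) is $O_q(X^{3/2+\varepsilon})$.

Over $\mathbf{Z}$, the method of Hardy and Littlewood \cite{HL} gives, under the Generalized Riemann Hypothesis, the exponent $5/2$ in (a) and $7/4$ in (b); see \cite{GS} for a recent discussion of (a). Under the same hypothesis Friedlander and Goldston \cite{FG} found the true order of the error, up to logarithms, for four or more primes, and in mean square for three or more. Parts (a) and (b) give the expected upper bounds in the two cases that remain. Over $\F_q[t]$, Weil's theorem bounds the error in the relevant exponential sums by $X^{3/4+\varepsilon}$ \cite{Hayes,BL,Por}, and this again leads to the exponents $5/2$, $7/4$ and $5/2$. For individual $h$, the binary problems were solved by Sawin and Shusterman \cite{SS} for odd $q>685090p^2$, and have recently been treated by Gou, Wang and Xu \cite{GWX} for odd $q>10^{200}$. To our knowledge, none of these results gives the exponents of Theorem \ref{main} over any fixed field.

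Our starting point is the note \cite{BT} of Bezrukavnikov and Tolmachov on exterior powers of a parabolic Springer sheaf on $\mathfrak{gl}_n$. They use the Fourier transform to exchange convolution and tensor product, and control the $k$th exterior power by the remark that a sum of $k$ elements of rank one has rank at most $k$. On companion matrices, their Grothendieck--Springer sheaf becomes the sheaf of roots of a polynomial, and $\Lambda$ is a combination of the traces of its exterior powers. The rank estimate, now for Hankel matrices, places the Fourier transforms of the powers with $k\le n/2$ on the major arcs. We show that the remaining powers have Fourier transforms whose large stalks are as rare as those of a semismall map. The use of singular loci follows Hooley and Katz \cite{Hoo} and, for factorization functions, Sawin \cite{Saw1,Saw2}.

We do not obtain a square-root error for each individual $h$ in the binary problems, nor a better uniform bound for the exponential sums. For small $q$ the theorem gives nothing new.

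\section{The sheaf of roots.}\label{roots}
Let $V_m$ be the space of binary forms of degree $m$, and put $V=V_n$, so that $\dim V=N$. We regard $M_n$ as an affine hyperplane in $V(\F_q)$, and $\PP^m=\PP(V_m)$ as the variety of effective divisors of degree $m$ on $\PP^1$. Let $\pi_m:(\PP^1)^m\to\PP^m$ be the sum map, and let $\cS_m$ be the summand of $\pi_{m*}\Ql$ on which $S_m$ acts by the sign. It has rank one on reduced divisors and vanishes elsewhere. Its trace function is $(-1)^m\mu$.

Let $L$ be a local system of rank one on a nonempty open set $U\subset\PP^1$, and let $L^{(m)}$ be the induced local system on the symmetric power $U^{(m)}\subset\PP^m$. By the K\"unneth formula, the groups
\[
\HH^*_c(U^{(m)},L^{(m)})\qquad\text{and}\qquad \HH^*_c(U^{(m)},L^{(m)}\otimes\cS_m)
\]
are the graded symmetric and exterior $m$th powers of $\HH^*_c(U,L)$. This has three consequences.
\begin{enumerate}
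\item[(i)] If $L$ is geometrically nontrivial, both are concentrated in degree $m$.
\item[(ii)] If $L$ is trivial, the first vanishes above degree $2m$. The second vanishes above degree $m+1$, since the line $\HH^2_c(U)$ can be used only once in an exterior power.
\item[(iii)] $\RG(\PP^m,\cS_m)=0$ for $m\ge3$.
\end{enumerate}

For $0\le k\le n$ consider
\[
\mathcal{V}_k=\{(D,f)\in\PP^k\times V: f\text{ vanishes on }D\},
\]
a vector bundle of rank $N-k$ over $\PP^k$. Let $K_k$ be the direct image of $\cS_k$ under the proper map $\mathcal{V}_k\to V$. The stalk of $K_1$ at $f\neq0$ has a basis indexed by the distinct roots of $f$, and the stalk of $K_k$ is its $k$th exterior power. By (iii), the stalk of $K_k$ at $0$ vanishes when $k\ge3$. On $M_n$ the trace function of $K_k$ is $(-1)^kF_k$, where
\[
F_k(f)=\sum_{d\mid f,\ \deg d=k}\mu(d).
\]
We have $F_n=\mu$, $\sum_kF_k=0$ and $\sum_kkF_k=-\Lambda$.

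For a function $F$ on a subset of a finite abelian group, extended by zero, write
\[
\cE(F)=\sum_{f_1+f_2=f_3+f_4}F(f_1)F(f_2)\overline{F(f_3)F(f_4)}.
\]
This is the average of $|\widehat F|^4$ over all characters, so $\cE^{1/4}$ is a norm.

\begin{theorem}\label{energy}
For $n/2<k\le n$, the function $F_k$ on $M_n$ satisfies $\cE(F_k)\le 2^{50n}q^{2n+4}$.
\end{theorem}

The case $k=n$ is Theorem \ref{main}(c).

\section{Fourier--Deligne transform.}\label{fourier}
For a complex $K$ on a vector space, let $\hK$ be the complex on the dual space whose stalk at $\alpha$ is $\RG_c(K\otimes\cL_\psi(\alpha))$. On a space of dimension $r$, the functor $K\mapsto\hK[r]$ is exact for the perverse $t$-structure \cite{KL}.

For an effective divisor $D$ of degree at most $n$, let $W_D\subset V^*$ be the annihilator of the forms vanishing on $D$. It has dimension $\deg D$. Put $\PP^k_\alpha=\{D\in\PP^k:\alpha\in W_D\}$. Integration along the fibres of $\mathcal{V}_k\to\PP^k$ gives
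\begin{equation}\label{stalk}
\hK_{k,\alpha}\simeq\RG(\PP^k_\alpha,\cS_k)[-2(N-k)].
\end{equation}
Define the \emph{rank} of $\alpha$ as the least degree of a divisor $D$ with $\alpha\in W_D$. By \eqref{stalk}, $\hK_k$ is supported on elements of rank at most $k$. Our geometric result concerns the range of $k$ in which this is no restriction.

\begin{theorem}\label{small}
Let $n/2<k\le n$. For every $i$, the set
\[
\Sigma_i=\{\alpha\in V^*:\HH^{N+i}(\hK_{k,\alpha})\ne0\}
\]
has dimension at most $N+2-2i$.
\end{theorem}

Perversity alone would give the bound $N-i$. In the next two sections we deduce Theorems \ref{energy} and \ref{main} from Theorem \ref{small}, and the last three sections prove it.

\section{Betti numbers.}
Fix $q$, $n$ and $k>n/2$. Let $\cE_\nu$ be the quantity $\cE(F_k)$ formed over the field with $Q=q^\nu$ elements. We first bound $\cE_\nu$ with constants that may depend on everything except $\nu$.

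Let $\tau$ be the trace function of $K_k$ on $V(\F_Q)$. The stalks of $\hK_k$ have bounded dimension, and by \cite{Del} the eigenvalues of Frobenius in degree $j$ have absolute value at most $Q^{j/2}$. By Theorem \ref{small}, $\Sigma_i$ has $O(Q^{N+2-2i})$ rational points. Hence
\[
\cE(\tau)=Q^{-N}\sum_\alpha|\widehat\tau(\alpha)|^4
=O\Big(Q^{-N}\max_i Q^{2(N+i)}Q^{N+2-2i}\Big)=O(Q^{2N+2}).
\]
The Fourier transform of the restriction of $\tau$ to an affine hyperplane is an average of translates of $\widehat\tau$, multiplied by roots of unity. Such a restriction therefore does not increase $\cE$, and
\begin{equation}\label{soft}
\cE_\nu=O(q^{\nu(2n+4)}).
\end{equation}

To control the constant, we write $\cE_\nu$ as an exponential sum on a variety cut out by quadrics. Parametrizations of low degree are used for the same purpose in \cite{GWX}. For $d$ monic of degree $k$, the classical evaluation of Ramanujan's sum reads
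\[
\mu(d)=\sum_{\deg x<k,\ (x,d)=1}\psi(x_{k-1}),
\]
where $x_{k-1}$ is the coefficient of $t^{k-1}$ in $x$. The condition $(x,d)=1$ holds if and only if $xy-zd=1$ for some $y,z$ with $\deg y<k$ and $\deg z<k-1$, and then $y,z$ are unique. Let $Y$ be the variety of tuples $(d_j,h_j,x_j,y_j,z_j)_{1\le j\le4}$, with $d_j,x_j,y_j,z_j$ of the shape just described and $h_j$ monic of degree $n-k$, such that
\[
x_jy_j-z_jd_j=1,\qquad d_1h_1+d_2h_2=d_3h_3+d_4h_4.
\]
Then $\cE_\nu$ is the sum over $Y(\F_Q)$ of $\psi\circ\operatorname{Tr}$ applied to a linear function. There are $4(n+3k-1)\le16n-4$ variables and $4(2k-1)+n\le9n-4$ equations, of degree at most $2$.

Katz \cite[Theorem 12]{Katz} proved that if $Y\subset\mathbf{A}^a$ is defined by $b$ equations of degree at most $e$, and $g$ is a polynomial of degree at most $e$, then $\sum_j\dim\HH^j_c(Y,\cL_\psi(g))\le3(e+2)^{a+b}$; see also \cite{WZ}. By the trace formula, $\cE_\nu=\sum_j\pm\lambda_j^\nu$ for all $\nu\geq1$, with at most $3\cdot4^{25n-8}<2^{50n}$ terms. Cancel equal $\lambda_j$ that occur with opposite signs. Each remaining nonzero $\lambda_j$ gives a pole of $\sum_\nu\cE_\nu z^\nu$ at $\lambda_j^{-1}$, so \eqref{soft} forces $|\lambda_j|\le q^{2n+4}$. Taking $\nu=1$ gives Theorem \ref{energy}.

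\section{Circle method.}
We now prove parts (a) and (b) of Theorem \ref{main}. For $q<8$ they follow from trivial bounds once $C$ is large, so let $q\ge8$. Put $m=\lfloor n/2\rfloor$. We will often use that $\varphi(A)\ge2^{-\deg A}|A|$.

For $\theta\in\F_q((t^{-1}))$, let $e(\theta)$ be $\psi$ of the coefficient of $t^{-1}$. For a function $F$ on $M_n$ write $\widehat F(\theta)=\sum_fF(f)e(-\theta f)$. Let $\mathbf{T}$ be a set of representatives for the $q^n$ classes of series of negative degree modulo series of degree less than $-n$. The value $|\widehat F(\theta)|$ depends only on the class of $\theta$. The reduced fractions $a/A$ with $A$ monic and $\deg a<\deg A\le m$ lie in distinct classes, and we choose $\mathbf{T}$ to contain them.

Let $c_A(f)=\sum_ae(af/A)$, summed over the units $a$ modulo $A$. Following \cite{HB}, put
\[
\Lambda^\sharp=\sum_{\deg A\le m}\frac{\mu(A)}{\varphi(A)}c_A,\qquad\Delta=\Lambda-\Lambda^\sharp.
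\]
Then $\widehat{\Lambda^\sharp}(a/A)=q^n\mu(A)/\varphi(A)$, and $\widehat{\Lambda^\sharp}$ vanishes on the rest of $\mathbf{T}$. We claim that
\begin{equation}\label{delta}
\cE(\Delta)\le C^nq^{2n+4}.
\end{equation}

Write $\Lambda=\sum_{k=0}^n(m+1-k)F_k$. Theorem \ref{energy} takes care of the terms with $k>m$. Let $\Lambda'$ be the sum of the other terms. The indicator function of the multiples of $d$ is $|d|^{-1}\sum_{A\mid d}c_A$, so
\[
\Lambda'=\sum_{\deg A\le m}w_Ac_A,\qquad w_A=\sum_{A\mid d,\ \deg d\le m}(m+1-\deg d)\frac{\mu(d)}{|d|}.
\]
We have $w_A=0$ unless $A$ is squarefree. For squarefree $A$ of degree $r$, expand
\[
\prod_{P\mid A}\big(1-x^{\deg P}/|P|\big)^{-1}=\sum_j\gamma_jx^j.
\]
Here $0\le\gamma_j\le2^{j+r}q^{-j}$ and $\sum_j\gamma_j=|A|/\varphi(A)$. The series $\sum_{(v,A)=1}\mu(v)x^{\deg v}/|v|$ equals $(1-x)\sum_j\gamma_jx^j$. Multiplying it by $(1-x)^{-2}$ and taking the coefficient of $x^{m-r}$, we get
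\[
w_A=\frac{\mu(A)}{|A|}\sum_{j\le m-r}\gamma_j,\qquad
\Big|w_A-\frac{\mu(A)}{\varphi(A)}\Big|\le2^{m+2}q^{-m-1}.
\]
So the Fourier transform of $\Lambda'-\Lambda^\sharp$ is bounded by $2^{m+2}q^{n/2}$, and \eqref{delta} follows.

We also need that, for $\deg A\le m$,
\begin{equation}\label{weil}
\sum_{(a,A)=1}|\widehat\Delta(a/A)|^2\le2n^2|A|q^n.
\end{equation}
Indeed, let $\eta(b)$ be the sum of $\Lambda$ over the class of $b$ modulo $A$, from which we subtract $q^n/\varphi(A)$ if $b$ is a unit. Then $\widehat\Delta(a/A)=\sum_b\eta(b)e(-ab/A)$. Weil's bound $|\sum_{f\in M_n}\Lambda(f)\chi(f)|\le nq^{n/2}$ for nonprincipal characters modulo $A$, together with orthogonality, shows that the units contribute at most $n^2q^n$ to $\sum_b|\eta(b)|^2$. The other classes contribute at most $n^2$. Parseval's identity gives \eqref{weil}.

Now substitute $\Lambda=\Lambda^\sharp+\Delta$ in
\[
R_u(h)=q^{-n}\sum_{\theta\in\mathbf{T}}e(\theta h)\prod_{j=1}^s\widehat\Lambda(u_j\theta).
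\]
The term without $\Delta$ is $q^{(s-1)n}\sum_{\deg A\le m}(\mu(A)/\varphi(A))^sc_A(h)$. The same sum over all $A$ is $q^{(s-1)n}\sing_s(h)$. To estimate the tail, note that $\sum_{\deg A\ge j}\varphi(A)^{-2}\le2(4/q)^j$, and that $|c_A(h)|=\varphi(\gcd(A,h))$ for squarefree $A$. For $s=3$, the sum over $\deg A>m$ is thus at most $2(4/q)^{m+1}$. For $s=2$ and $h\ne0$, the terms with a given value of $\gcd(A,h)$ obey the same bound, and there are at most $2^n$ such values. In both cases the tail is at most $C^nq^{-n/2}$, which is admissible.

Let $s=2$. By Parseval's identity and \eqref{weil}, each of the two terms with one $\Delta$ has square sum over $h$ at most
\[
q^{-n}\sum_{\deg A\le m}\frac{q^{2n}}{\varphi(A)^2}\,2n^2|A|q^n\le C^nq^{2n}.
\]
The term with two has square sum at most $\cE(\Delta)$, by the Cauchy--Schwarz inequality. This proves (a).

Let $s=3$. By \eqref{weil} and the Cauchy--Schwarz inequality, the terms with one and with two factors $\Delta$ are bounded respectively by
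\[
q^n\sum_{\deg A\le m}\frac{2n|A|q^{n/2}}{\varphi(A)^2}\qquad\text{and}\qquad
\sum_{\deg A\le m}\frac{2n^2|A|q^n}{\varphi(A)}.
\]
Both are at most $C^nq^{3n/2}$. By H\"older's inequality, the last term is at most $\cE(\Delta)^{3/4}\le C^nq^{3n/2+3}$. This proves (b).

\section{Singular hyperplane sections.}
It remains to prove Theorem \ref{small}. From here on $k>n/2$ is fixed, so that $k\ge3$, and we write $K=K_k$.

For $\alpha\ne0$, let $X_\alpha\subset(\PP^1)^n$ be the hypersurface $\alpha(l_1\cdots l_n)=0$, where $l_j$ is a linear form vanishing at the $j$th coordinate. Put $f=l_1\cdots l_n$ and $D=\operatorname{div}f$. The equation is linear in each $l_j$, so a point is singular exactly when $\alpha$ kills all the spaces $(f/l_j)V_1$. By Lagrange interpolation, these spaces span the forms vanishing on $D-D_{\mathrm{red}}$. The image of the singular locus under the finite map $\pi_n$ is therefore
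\[
Z_\alpha=\{D\in\PP^n:\alpha\in W_{D-D_{\mathrm{red}}}\}.
\]

\begin{lemma}\label{singular}
If $0\ne\alpha\in\Sigma_i$ and $i\ge1$, then $Z_\alpha$ is nonempty and $\dim Z_\alpha\ge i-1$.
\end{lemma}

Away from $0$, the sheaf $K$ is the pullback of the summand $\overline K$ of $\pi_{n*}\Ql$ on which $S_k\times S_{n-k}$ acts by $\operatorname{sgn}\boxtimes1$. By (iii), $K_{}$ has zero stalk at $0$ and $\RG(\PP^n,\overline K)=0$. Integration along the lines through $0$ then gives
\[
\hK_\alpha\simeq\RG(\PP^n_\alpha,\overline K)[-2].
\]
This is the $(\operatorname{sgn}\boxtimes1)$-isotypic part of $\RG(X_\alpha,\Ql)[-2]$.

Put $\delta=\dim Z_\alpha$, with $\delta=-1$ if $Z_\alpha$ is empty. Let $\iota$ be the inclusion of $X_\alpha$ in $T=(\PP^1)^n$. Since $X_\alpha$ is a hypersurface in a smooth variety, the source and target of the Gysin morphism $\Ql[n-1]\to\iota^!\Ql[n+1]$ are perverse. The morphism is invertible on the smooth locus. Its cone thus lies in $\pD^{\le0}$ and is supported in dimension at most $\delta$, so it has no hypercohomology above degree $\delta$. It follows that $\HH^a(X_\alpha)\to\HH^{a+2}_{X_\alpha}(T)$ is injective for $a\ge n+\delta+1$.

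The complement of $X_\alpha$ is affine of dimension $n$, so $\HH^{a+2}_{X_\alpha}(T)\to\HH^{a+2}(T)$ is injective for $a\ge n$. Both maps are $S_n$-equivariant, and $\operatorname{sgn}\boxtimes1$ does not occur in $\HH^*(T)$. Hence $\HH^{N+i}(\hK_\alpha)=0$ for $i\ge\delta+2$, which is the assertion of the lemma.

\section{Restriction to the span of a divisor.}
Large singular loci do occur, along the subspaces $W_G$. We will show that $\hK$ is nevertheless almost semiperverse on these subspaces. This is a cohomological counterpart of \eqref{weil}.

Let $J$ be a connected commutative affine algebraic group over a finite field. For any finite extension $\F$ and any character $\chi$ of $J(\F)$, the Lang isogeny gives a multiplicative local system $\cL_\chi$ of rank one. It is geometrically nontrivial if $\chi\neq1$. The following criterion is in the spirit of the work of Gabber and Loeser \cite{GL} on tori.

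\begin{lemma}\label{mellin}
Let $\cG$ be a complex on $J$. Suppose that $\HH^j_c(J,\cG\otimes\cL_\chi)=0$ for all $\chi\ne1$ and $j>c$, and that $\HH^j_c(J,\cG)=0$ for $j>c+\dim J$. Then $\cG\in\pD^{\le c}$.
\end{lemma}

We argue by induction on $\dim J$, the case of a point being clear. After extending the field, choose a subgroup $H$ isomorphic to $\Ga$ or $\Gm$, and let $\varpi:J\to J/H$ be the projection. It is smooth and affine of relative dimension one, so $\varpi_!$ has perverse amplitude $[0,1]$ by \cite[4.1.2, 4.2.4]{BBD}. Suppose that the top nonzero perverse cohomology $\cP=\pH^j(\cG)$ has $j>c$. For every $\chi$, the amplitude bound gives an isomorphism and a surjection
\begin{align*}
\pH^{j+1}\varpi_!(\cG\otimes\cL_\chi)&\xrightarrow{\ \sim\ }\pH^1\varpi_!(\cP\otimes\cL_\chi),\\
\pH^{j}\varpi_!(\cG\otimes\cL_\chi)&\twoheadrightarrow\pH^0\varpi_!(\cP\otimes\cL_\chi).
\end{align*}

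The complex $\varpi_!\cG$ satisfies the hypothesis on $J/H$ with $c+1$ in place of $c$. By induction $\pH^1\varpi_!\cP=0$, so $\cP'=\varpi^*\varpi_!\cP[1]$ is perverse. If $\chi$ is nontrivial on $H$, then $\varpi_!(\cG\otimes\cL_\chi)$ satisfies the hypothesis with $c$ itself, and so $\varpi_!(\cP\otimes\cL_\chi)=0$. By Fourier inversion on $H(\F)$, the trace function $t_{\cP}$ is $H(\F)$-invariant for every $\F$. Therefore
\[
t_{\cP'}=-|H(\F)|\,t_{\cP}.
\]
Trace functions over all finite extensions determine a class in the Grothendieck group \cite[Th\'eor\`eme 1.1.2]{Lau}. Hence $[\cP']+[\cP(-1)]$ equals $0$ if $H=\Ga$, and equals $[\cP]$ if $H=\Gm$. Comparing lengths, we get $\cP'=0$ in either case. Then $t_{\cP}=0$ and $\cP=0$, a contradiction. The lemma is proved.

\begin{lemma}\label{span}
Let $G$ be an effective divisor of degree $r$, with $n-k<r\le n$. Then $\dim(\Sigma_i\cap W_G)\le r-i+1$ for all $i$.
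\end{lemma}

Extend the field so that the points of $G$ are rational and some rational linear form $\lambda$ vanishes at none of them. Let $\rho:V\to\HH^0(G,\mathcal{O}(n))=W_G^*$ be the restriction map. Then $\hK|_{W_G}$ is the Fourier transform of $\rho_!K$. By exactness of the Fourier transform, it suffices to prove that
\begin{equation}\label{semi}
\rho_!K[N]\in\pD^{\le1}.
\end{equation}
Indeed, $\hK|_{W_G}[N+r]$ then lies in $\pD^{\le1}$, and this is the required inequality.

Condition \eqref{semi} can be checked on strata. For $0\le E\le G$, consider the stratum of sections whose scheme of zeros is $E$, and put $G'=G-E$. Its preimage in $V$ consists of the forms $f_Ef'$, where $f_E$ is a fixed equation of $E$ and $f'\in V_{n-\deg E}$ has no zero on $G'$. The map $f'\mapsto f'/\lambda^{n-\deg E}$ identifies the stratum with the group
\[
J=\HH^0(G',\mathcal{O})^\times,\qquad\dim J=r-\deg E.
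\]
We check the hypothesis of Lemma \ref{mellin} for it. We may discard $f'=0$, where $K$ vanishes. Then $\RG_c(J,\rho_!K\otimes\cL_\chi)$ is the compactly supported cohomology, with coefficients in $\cS_k\otimes\cL_\chi(f')$, of the variety of pairs $(D,f')$ in which $D$ is reduced of degree $k$ and $D\le E+\operatorname{div}f'$.

Stratify this variety by $E_1=\gcd(D,E)$. On a stratum we can write uniquely $D=E_1+D_1$ and $\operatorname{div}f'=D_1+D_2$. Here $D_1$ is any reduced divisor on $U_1=\PP^1\setminus G$, and $D_2$ is any effective divisor on $U=\PP^1\setminus G'$, of respective degrees
\[
a=k-\deg E_1,\qquad b=n-k-\deg(E-E_1).
\]
Thus $a+b=n-\deg E$ and $b\le n-k\le r-1$. The stratum is a $\Gm$-torsor over the locus in $U_1^{(a)}\times U^{(b)}$ where $D_1$ is reduced, and $\cS_k$ restricts geometrically to the pullback of $\cS_a$.

If $\chi$ is nontrivial on the scalars, integration along the torsor gives zero. Otherwise $\cL_\chi$ descends to the quotient $\overline J$ of $J$ by the scalars. Let $L$ be its pullback under the Abel--Jacobi map $U\to\overline J$. By multiplicativity, our coefficient sheaf is pulled back from $(L^{(a)}\otimes\cS_a)\boxtimes L^{(b)}$, and the torsor raises cohomological degrees by at most $2$.

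If $\chi\ne1$, then $L$ is geometrically nontrivial. Indeed, for large $j$ the map $U^{(j)}\to\overline J$ is a bundle of affine spaces, along which $\cL_\chi$ pulls back to $L^{(j)}$. By (i), the cohomology of the stratum then vanishes above degree
\[
a+b+2\le N+1.
\]
If $\chi=1$, then by (ii) it vanishes above degree
\[
(a+1)+2b+2=N+2+b-\deg E\le N+1+\dim J.
\]
So Lemma \ref{mellin} applies to $\rho_!K[N]$ on $J$ with $c=1$. This proves \eqref{semi}, and with it Lemma \ref{span}.

\section{Rank estimate.}
Theorem \ref{small} is trivial for $i\le1$, so let $i\ge2$. We divide $\Sigma_i$ according to rank.

Suppose first that $\alpha\in\Sigma_i$ has rank $r\le n-k$, and choose a divisor $A$ of degree $r$ with $\alpha\in W_A$. Two coprime binary forms of degrees $a$ and $b$ generate all forms of degree at least $a+b-1$. Since $r+k\le n$, it follows that $W_A\cap W_D=W_{\gcd(A,D)}$ for every $D\in\PP^k$. By the minimality of $r$, we obtain
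\[
\PP^k_\alpha=A+\PP^{k-r}.
\]
The restriction of $\cS_k$ to this subspace is zero if $A$ is not reduced. Otherwise it is geometrically the extension by zero of $\cS_{k-r}$ from $(\PP^1\setminus A)^{(k-r)}$. By \eqref{stalk} and (ii),
\[
N+i\le2(N-k)+(k-r+1),\qquad\text{that is,}\qquad r\le n-k+2-i.
\]
Elements of rank $r$ lie in an $r$-dimensional family of $r$-dimensional subspaces. So this part of $\Sigma_i$ has dimension at most $2(n-k+2-i)$. As $2(n-k)\le N-2$, this is at most $N+2-2i$.

Now let $\Sigma_i'$ be the set of elements of $\Sigma_i$ of rank greater than $n-k$. We count in two ways the dimension of the constructible set
\[
Z=\{(D,\alpha)\in\PP^n\times\Sigma_i':\alpha\in W_{D-D_{\mathrm{red}}}\}.
\]
By Lemma \ref{singular}, its fibre over each $\alpha\in\Sigma_i'$ has dimension at least $i-1$. On the other hand, the divisors $D$ with exactly $j$ distinct points form a set of dimension $j$, and for them $G=D-D_{\mathrm{red}}$ has degree $n-j$. The fibre of $Z$ over such a $D$ is empty unless $n-j>n-k$. In that case it has dimension at most $n-j-i+1$, by Lemma \ref{span}. Therefore $\dim Z\le n-i+1$, and
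\[
\dim\Sigma_i'\le(n-i+1)-(i-1)=N+1-2i.
\]
Theorem \ref{small} is proved, and with it Theorems \ref{energy} and \ref{main}.

\end{document}
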